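\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newenvironment{proof}
      {\medskip\noindent{\bf Proof:}\hspace{1mm}}
      {\hfill$\Box$\medskip}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Testing perfection is exponentially hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An $\epsilon$-tester for a graph property distinguishes graphs with the property from graphs that are $\epsilon$-far from it. Alon and Fox proved that testing perfectness takes a superpolynomial number of queries. Their bound, $\epsilon^{-\Omega(\log(1/\epsilon))}$, is inherited from the triangle removal lemma. We show that $2^{\Omega(1/\sqrt{\epsilon})}$ queries are necessary, even for adaptive testers with two-sided error, and that the induced removal lemma for $C_5$ requires an exponential bound. We also construct a fixed graph $H$ such that testing for induced $H$-free perfect graphs, or just for induced $H$-freeness, takes a number of queries which is a tower of twos of height $\Omega(1/\sqrt{\epsilon})$. Hence the bound of Conlon and Fox for the induced graph removal lemma, a tower of height polynomial in $\epsilon^{-1}$, is best possible up to the degree of the polynomial.
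\end{abstract}

\section{Introduction}

Graph property testing, which began with the work of Goldreich, Goldwasser, and Ron \cite{GGR}, asks how much of a large graph one has to inspect in order to decide approximately whether it has a given property. A {\it property} is an isomorphism-closed class $\mathcal{P}$ of graphs. An $n$-vertex graph is {\it $\epsilon$-far} from $\mathcal{P}$ if it differs in at least $\epsilon n^2$ pairs from every member of $\mathcal{P}$ on the same vertex set.

An {\it $\epsilon$-tester} for $\mathcal{P}$ is a randomized algorithm that knows $n$ and queries entries of the adjacency matrix. It must accept each member of $\mathcal{P}$, and reject each graph that is $\epsilon$-far from $\mathcal{P}$, with probability at least $2/3$. It is {\it one-sided} if it never rejects a member of $\mathcal{P}$. Queries are counted in the worst case over inputs of all sizes. A property is {\it easily testable} if it has one-sided testers making polynomially many queries in $\epsilon^{-1}$, and {\it hard} if it does not. The lower bounds in this paper apply to all testers, including those that are adaptive and not one-sided.

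Most of what is known about testing hereditary properties comes from removal lemmas. Let $H$ be a graph on $h$ vertices. The graph removal lemma, which goes back to Ruzsa and Szemer\'edi \cite{RuSz}, guarantees $\delta n^h$ copies of $H$ in every $n$-vertex graph that is $\epsilon$-far from being $H$-free, where $\delta=\delta(\epsilon,H)>0$. Define $\tow(0)=1$ and $\tow(i+1)=2^{\tow(i)}$. Fox \cite{Fo} proved that one can take $\delta^{-1}=\tow(O(\log \epsilon^{-1}))$. In the other direction, Behrend's construction \cite{Be} and its variants give $\delta^{-1}\geq\epsilon^{-\Omega(\log(1/\epsilon))}$ for every nonbipartite $H$; see \cite{RuSz,Al}.

The analogous statement for induced copies is due to Alon, Fischer, Krivelevich, and Szegedy \cite{AFKS}. Conlon and Fox \cite{CF} showed that it holds with $\delta^{-1}$ a tower of height polynomial in $\epsilon^{-1}$. The graphs $H$ for which a polynomial bound holds are now completely known \cite{AS06,AF}, the last case, $C_4$, having been settled in \cite{LFZ,C4}. For the remaining graphs there has been a very large gap. To our knowledge, no lower bound beyond the Behrend-type one was known for any fixed $H$. We refer to \cite{GS} for a survey.

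A graph is {\it perfect} if the chromatic number equals the clique number in each of its induced subgraphs. Examples include the {\it comparability graphs}, whose edges can be oriented transitively. In this paper a {\it hole} is an induced cycle of length at least five, and an {\it antihole} is a hole of the complement. The strong perfect graph theorem \cite{CRST} says that the perfect graphs are exactly those with no odd hole and no odd antihole. By a general theorem of Alon and Shapira \cite{AS08}, perfectness can be tested with a number of queries depending only on $\epsilon$. Alon and Fox \cite{AF} proved that it is hard, by a reduction from triangle-freeness. This gives the lower bound $\epsilon^{-\Omega(\log(1/\epsilon))}$, and the reduction cannot give more without progress on the triangle removal lemma. Our first result is an exponential bound.

\begin{theorem}\label{perfectmain}
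Every $\epsilon$-tester for perfectness makes $2^{\Omega(1/\sqrt{\epsilon})}$ queries.
\end{theorem}

The proof applies to every property that contains all perfect graphs without holes and contains no graph with an induced $C_5$. It therefore also covers having no odd hole, having no hole, and induced $C_5$-freeness. For the last of these it gives the following.

\begin{theorem}\label{C5main}
For all sufficiently small $\epsilon>0$ and all $n\geq n_0(\epsilon)$, there is a graph on $n$ vertices which is $\epsilon$-far from being induced $C_5$-free and has at most $2^{-1/(10\sqrt{\epsilon})}n^5$ induced copies of $C_5$.
\end{theorem}

One would like to know whether the towers that come from the regularity method are really needed. We are unable to decide this for perfectness itself. We show that they are needed once a single further induced subgraph is excluded, and that they are needed in the induced removal lemma.

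\begin{theorem}\label{towermain}
There are a comparability graph $H$, on $h$ vertices, and a constant $c>0$ such that the following hold for all sufficiently small $\epsilon>0$.
\begin{enumerate}
\item[(a)] For all $n\geq n_0(\epsilon)$, some comparability graph on $n$ vertices is $\epsilon$-far from being induced $H$-free and has at most $n^h/\tow(c/\sqrt{\epsilon})$ induced copies of $H$.
\item[(b)] Every $\epsilon$-tester for induced $H$-freeness, and every $\epsilon$-tester for the class of induced $H$-free perfect graphs, makes at least $\tow(c/\sqrt{\epsilon})$ queries.
\end{enumerate}
\end{theorem}

Together with \cite{CF}, this shows that for this $H$ the best $\delta^{-1}$ in the induced removal lemma is $\tow(\epsilon^{-\Theta(1)})$. Together with \cite{Fo}, it shows that induced $H$-freeness is far harder to test than the absence of any fixed, not necessarily induced, subgraph.

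Behrend-type constructions are far from being $H$-free because they contain many edge-disjoint copies of $H$. In our graphs a tiny set of pairs meets all the induced copies. However, changing these pairs creates new copies, destroying those creates others, and eventually a dense set of pairs has to be changed. The closest earlier work is the recent counterexample of OpenAI \cite{OAI} to polynomial removal for ordered binary matrices, which uses this phenomenon to obtain a bound of $\exp(\Omega(\epsilon^{-1/2}))$. Two ideas used below appear there: propagating forced entries along a random branch of a binary tree, and using many copies of a rigid anchor to make one forbidden pattern express many local constraints. That construction relies on the row and column orders, which cannot be edited. For Theorem \ref{perfectmain} we have no such orders, and we must control odd holes and antiholes of all lengths. For Theorem \ref{towermain} the propagation has to survive many more than $\epsilon^{-1}$ steps, which calls for a different mechanism.

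Theorems \ref{perfectmain} and \ref{C5main} are proved in the next section. In Section \ref{forcesect} we build a system of local rules which forces an extremely sparse set of edges, and in Section \ref{towersect} we encode these rules by one induced subgraph and deduce Theorem \ref{towermain}. The last section contains some open problems. Heights of towers are rounded down, and constants have not been optimized.

\section{Testing perfectness is exponentially hard}\label{perfsect}

It is convenient to work with weights. A {\it weighted graph} is a graph $F$ with a positive probability distribution $\mu$ on its vertices. A pair $xy$ of distinct vertices has weight $\mu(x)\mu(y)$, and the weight of a set of pairs is the sum of their weights. A {\it blow-up} of $F$ replaces each vertex $x$ by a possibly empty independent set $V_x$ and each edge by a complete bipartite graph. It {\it avoids} a set $Z$ of pairs if $V_x$ or $V_y$ is empty for each $xy\in Z$. The following lemma is routine; related arguments for two-sided testers appear in \cite{GT,AS06}.

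\begin{lemma}\label{reduce}
Let $H$ be a graph on $h\geq 5$ vertices, $F$ a weighted graph, $Z$ a set of pairs of weight at most $\delta\leq 1/16$, and $\mathcal{P}$ a property. Suppose that
\begin{itemize}
\item every induced $H$-free graph on $V(F)$ differs from $F$ in a set of pairs of weight at least $4\epsilon$;
\item all members of $\mathcal{P}$ are induced $H$-free, and $\mathcal{P}$ contains every blow-up of $F$ that avoids $Z$.
\end{itemize}
Then, for all large $n$, some $n$-vertex blow-up of $F$ is $\epsilon$-far from being induced $H$-free and has at most $\delta n^h$ induced copies of $H$. Moreover, every $\epsilon$-tester for $\mathcal{P}$ makes $\Omega(\delta^{-1/4})$ queries.
\end{lemma}
\begin{proof}
Form a blow-up $G$ by putting each of $n$ vertices independently into $V_x$ with probability $\mu(x)$. For large $n$, with probability at least $0.99$ we have $\mu(x)n/2\leq |V_x|\leq 2\mu(x)n$ for all $x$. Suppose this happens, and that changing $m$ pairs makes $G$ induced $H$-free. Pick a random vertex from each $V_x$. In the changed graph these vertices induce an induced $H$-free graph on $V(F)$, which differs from $F$ in expected weight at most $4m/n^2$. Hence $m\geq\epsilon n^2$. An induced copy of $H$ in $G$ is itself a blow-up of $F$, so it does not avoid $Z$. Thus there are at most $4\delta n^2\binom{n}{h-2}\leq\delta n^h$ copies.

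Next let $s=\lfloor\delta^{-1/2}/4\rfloor$ and draw $x_1,\ldots,x_s$ independently from $\mu$. Form a blow-up $G_1$ by giving each of the $n$ vertices an independent uniform index $i\in[s]$ and putting it into $V_{x_i}$. With probability at least $1-s^2\delta\geq 15/16$, it avoids $Z$. So an $\epsilon$-tester accepts $G_1$ with probability at least $5/8$, and accepts $G$ with probability at most $1/3+0.01<3/8$.

Suppose the tester makes at most $t$ queries, and reveal the random choices for a vertex when it first occurs in a query. As long as the revealed indices are distinct, the corresponding vertices of $F$ are independent samples from $\mu$, just as for $G$. An index is repeated with probability at most $\binom{2t}{2}/s$. Therefore $2t^2/s\geq 1/4$, as required.
\end{proof}

Fix $k\geq 1$. We define a graph $F_k$. Start with the rooted binary tree whose nodes of depth $\ell\leq k$ are the strings in $\{0,1\}^{\ell}$. Denote the leaf $x\in\{0,1\}^k$ by $a_x$, and give it a single child $b_x$, of depth $k+1$, which carries the same string $x$. Let $A$ and $B$ be the sets of all $a_x$ and of all $b_x$, and let
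$$Z=\{a_xb_x : x\in\{0,1\}^k\}.$$
Two nodes are adjacent in $F_k$ if one is an ancestor of the other, except that the pairs in $Z$ are not edges. In particular, $A\cup B$ is independent.

Add a clique $C=C_1\cup\ldots\cup C_k$, where $C_j=\{c_j^0,d_j^0,c_j^1,d_j^1\}$. A node of depth $\ell$ with string $w$ is complete to $C_j$ if $\ell\leq j-2$, and has no neighbor in $C_j$ if $\ell=j-1$. For $\ell\geq j$, its neighborhood in $C_j$ is given by the following table.
$$
\begin{array}{c|cc}
 & w_j=0 & w_j=1\\ \hline
\ell=j & \{c_j^0\} & \{c_j^0,d_j^0,c_j^1\}\\[2pt]
\ell>j & \{d_j^0\} & \{c_j^0,d_j^0,d_j^1\}
\end{array}
$$
The two sets in each column are incomparable, while each set in the first column is contained in each set in the second.

Finally, add an induced path $z_1z_2z_3$ whose vertices are complete to $C$ and to all nodes of depth less than $k$. Join $z_1$ to all of $A$ and $z_3$ to all of $B$. There are no further edges.

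Divide the vertices into $R=5k+5$ classes: one for each of the $k+2$ depths, and a singleton for each of the other $4k+3$ vertices. Give each class weight $1/R$, spread uniformly over its vertices. The weight of $Z$ is then $2^{-k}R^{-2}$.

\begin{theorem}\label{far}
Every induced $C_5$-free graph on $V(F_k)$ differs from $F_k$ in a set of pairs of weight at least $R^{-2}$.
\end{theorem}
\begin{proof}
Suppose that $F'$ is induced $C_5$-free and the changed pairs have weight less than $R^{-2}$. Call the root, the vertices of $C$, and $z_1,z_2,z_3$ {\it fixed}. Choose $x\in\{0,1\}^k$ uniformly, let $v_0,\ldots,v_{k+1}$ be the branch from the root to $b_x$, and let $S$ consist of this branch and the fixed vertices. A pair $uv$ with $v$ fixed lies in $S$ with probability $R\mu(u)=R^2\mu(u)\mu(v)$. So for some $x$, no pair in $S$ containing a fixed vertex has been changed. Fix such an $x$.

We show by induction on $j=0,\ldots,k$ that $v_jv_i$ is an edge of $F'$ for all $i>j$. This holds for $j=0$ because the root is fixed. Let $1\leq j<i$, and put $c=c_j^{x_j}$ and $d=d_j^{x_j}$. By the induction hypothesis and the table, $v_j,v_{j-1},v_i,d,c$ is a cycle in $F'$, and none of $v_jd$, $v_ic$, $v_{j-1}c$, $v_{j-1}d$ is an edge. The cycle has a chord, which can only be $v_jv_i$.

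In particular, $a_xb_x$ is an edge of $F'$. But then $a_x,z_1,z_2,z_3,b_x$ is an induced $C_5$, a contradiction.
\end{proof}

\begin{theorem}\label{berge}
Every blow-up of $F_k$ that avoids $Z$ has no hole and no odd antihole, and hence is perfect.
\end{theorem}
\begin{proof}
No two vertices of a hole or antihole have the same neighborhood in it. It therefore suffices to consider an induced subgraph $G$ of $F_k$ that contains no pair of $Z$.

We first dispose of $z_1,z_2,z_3$. In a hole or antihole, every vertex has two nonneighbors that are adjacent to each other. The nonneighbors of $z_2$ form the independent set $A\cup B$, so $z_2$ lies in no hole or antihole. The nonneighbors of $z_1$ form the set $B\cup\{z_3\}$, and those of $z_3$ form $A\cup\{z_1\}$. So a hole or antihole through one of $z_1,z_3$ contains both, together with some $a\in A$ and $b\in B$. The edges $z_1a$ and $z_3b$ form an induced matching, which is impossible in an antihole. A hole is also impossible, since every neighbor of $a$ other than $z_1$ is adjacent to $z_1$. Hence we may assume that $G$ consists of nodes and vertices of $C$.

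Two nodes of $G$ are adjacent exactly when one is an ancestor of the other. So in an induced path on three nodes, the middle node is an ancestor of both ends. It follows that no four nodes induce a path or a cycle. We also need the following fact.

\medskip\noindent
$(*)$ {\it Let $u,w$ be nonadjacent nodes of $G$. There are no $c,c'\in C$ such that $c$ is adjacent to $u$ but not $w$, $c'$ is adjacent to $w$ but not $u$, and each of $c,c'$ has a nonneighbor among the common ancestors of $u$ and $w$.}

\medskip\noindent
To see this, let $j$ be the first position in which the strings of $u$ and $w$ differ. For $i<j$, the two nodes have the same neighbors in $C_i$. Their common ancestors have depth at most $j-1$, and so are complete to $C_i$ for $i>j$. Thus $c,c'\in C_j$. But the neighborhoods of $u$ and $w$ in $C_j$ come from different columns of the table, so one contains the other. This proves $(*)$.

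A hole contains at most two vertices of the clique $C$, and if it contains two then they are consecutive. Since no four nodes induce a path, the hole has the form $u,v,w,c',c$ with $u,v,w$ nodes and $c,c'\in C$. Here $v$ is a common ancestor of $u$ and $w$, contradicting $(*)$.

Now consider an odd antihole, ordered cyclically so that consecutive vertices are nonadjacent. No two vertices of $C$ are consecutive, so the number of consecutive pairs of nodes is odd. In the complement of $G$, no four nodes induce a path or a matching of two edges. Hence at most one maximal run of consecutive nodes has more than one node, and that run has at most three. By parity there is exactly one consecutive pair of nodes $u,w$. The cyclic order thus contains $v',c',u,w,c,v$, where $c,c'\in C$ and $v,v'$ are nodes, which coincide if the length is five. Both $v$ and $v'$ are adjacent to $u$ and $w$, so they are common ancestors. This again contradicts $(*)$.

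Perfectness now follows from the strong perfect graph theorem.
\end{proof}

For small $\epsilon$, let $k=\lfloor 1/(10\sqrt{\epsilon})\rfloor-1$. Then $R^{-2}\geq 4\epsilon$, and $Z$ has weight at most $\delta=2^{-1/(10\sqrt{\epsilon})}$. By Theorems \ref{far} and \ref{berge}, Lemma \ref{reduce} applies with $H=C_5$ and $F=F_k$. This proves Theorems \ref{perfectmain} and \ref{C5main}, as well as the extension stated after Theorem \ref{perfectmain}.

\section{Forcing a very sparse set of edges}\label{forcesect}

In this section graphs may have loops. Let $\Gamma$ be a graph whose vertex set is divided into {\it parts}. A {\it rule} consists of a set of variables, each with a {\it range} which is a union of parts, some pairs of variables called {\it premises}, and one more pair called the {\it conclusion}. The rule is {\it bipartite} if the premises and the conclusion together form a bipartite graph. A graph $\Gamma'$ with $V(\Gamma')\subseteq V(\Gamma)$ {\it obeys} the rule if the following holds: whenever the variables are assigned vertices of $\Gamma'$ from their ranges, not necessarily distinct, so that all premises are edges of $\Gamma'$, the conclusion is an edge of $\Gamma'$ too.

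For a vertex $x$ in a part $P$, let $\nu(x)=1/|P|$. An edge of $\Gamma$ is {\it lost} if its ends lie in $V(\Gamma')$ but it is not an edge of $\Gamma'$. The {\it loss} of $\Gamma'$ is
$$\sum_{x\notin V(\Gamma')}\nu(x)+\sum_{xy\ \mathrm{lost}}\nu(x)\nu(y).$$

\begin{theorem}\label{force}
There are absolute constants $\ell$ and $0<\eta<1$ such that for every $k\geq 1$ there are a graph $\Gamma$ with $O(k)$ parts, two distinct parts $P,P'$, and $O(k)$ bipartite rules with at most $\ell$ variables each, with the following properties.
\begin{enumerate}
\item[(i)] $\Gamma$ obeys the rules, and its edge density between $P$ and $P'$ is at most $1/\tow(k)$.
\item[(ii)] Every $\Gamma'$ that obeys the rules and has loss at most $\eta$ has an edge between $P$ and $P'$.
\end{enumerate}
\end{theorem}

Here is the idea. The vertices carry values of levels $0,\ldots,k$. As in Gowers' construction for the regularity lemma \cite{Go}, a value of one level is a function on a set from the previous level, so the number of values grows exponentially with each level. The rules force edges between vertices with equal values by comparing these functions one coordinate at a time. There are now so many coordinates that any set of vertices reserved for one step of the comparison could be deleted at almost no cost. We therefore let each {\it pair} of vertices determine a step, through an inner product. Relations between inner products are verified by auxiliary vertices which individually reveal nothing about the step, using the random masking familiar from instance hiding \cite{BF}. Damaged coordinates are recovered with an error-correcting code.

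\subsection{Two lemmas}

The code is an expander code in the sense of Tanner \cite{Ta} and Sipser and Spielman \cite{SS}. We call a map from a field to itself {\it affine} if it is the sum of an additive map and a constant.

\begin{lemma}\label{code}
There are an integer $D$ and a finite set $\Delta$ such that for every prime $p$, the field $\FF$ of order $q=p^2$ admits affine maps $g_1,\ldots,g_D$ and a set $\mathcal{C}$ of at least $2^q$ functions $\FF\to\Delta$ with the following property.

For $I\subseteq[D]$ and $\sigma_i,\sigma\in\Delta$, call $(I,(\sigma_i)_{i\in I},\sigma)$ an {\rm inference} if $f(z)=\sigma$ for all $f\in\mathcal{C}$ and $z\in\FF$ that satisfy $f(g_i(z))=\sigma_i$ for every $i\in I$. Then each nonempty $U\subseteq\FF$ with $|U|\leq q/100$ contains a point $z$ such that, with $I=\{i:g_i(z)\notin U\}$, the triple $(I,(f(g_i(z)))_{i\in I},f(z))$ is an inference for every $f\in\mathcal{C}$.

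In particular, distinct members of $\mathcal{C}$ differ at more than $q/100$ points.
\end{lemma}
\begin{proof}
Identify the additive group of $\FF$ with $\mathbb{Z}_p^2$. The eight affine permutations sending $(x,y)$ to $(x\pm 2y,y)$, $(x\pm(2y+1),y)$, $(x,y\pm 2x)$ and $(x,y\pm(2x+1))$ define the Margulis--Gabber--Galil multigraph. All its nontrivial eigenvalues have absolute value at most $5\sqrt{2}<8$; see \cite[Theorem 8.2]{HLW}. A suitable fixed power of this multigraph is $D$-regular, with $D\geq 8$, and has nontrivial eigenvalues of absolute value at most $D/100$. It is given by affine permutations $g_1,\ldots,g_D$, and there is an involution $i\mapsto i^*$ with $g_{i^*}=g_i^{-1}$.

By the Gilbert--Varshamov bound, there is a subspace $\Delta\subseteq\{0,1\}^D$ of dimension at least $3D/4$ whose distinct members differ in more than $D/50$ coordinates. Let $\mathcal{C}$ consist of the functions $f:\FF\to\Delta$ with $f(z)_i=f(g_i(z))_{i^*}$ for all $z$ and $i$. There are at most $Dq/2$ distinct nontrivial equations here, so $\mathcal{C}$ has dimension at least $Dq/4\geq q$.

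By the eigenvalue bound, the number of pairs $(z,i)$ with $z,g_i(z)\in U$ is at most $D|U|^2/q+D|U|/100\leq D|U|/50$. So some $z\in U$ has $|I|\geq 49D/50$. For any member of $\mathcal{C}$ and any point, the symbols at the images of the point under $g_i$, $i\in I$, determine the coordinates in $I$ of the symbol at the point, and hence the whole symbol. This gives the inference. For the last assertion, take $U$ to be the set where two members differ.
\end{proof}

Let $\FF$ be a field of order $q$ and let $A\subseteq\FF^5$ be nonempty. Call $t\in\FF^5$ {\it typical} for $A$ if for every $z\in\FF$ at least $|A|/(2q)$ elements $a\in A$ satisfy $t\cdot a=z$.

\begin{lemma}\label{typical}
At most $4q^7/|A|$ vectors are not typical for $A$.
\end{lemma}
\begin{proof}
Let $N(t,z)$ count the $a\in A$ with $t\cdot a=z$. For distinct $a,a'$, exactly $q^4$ vectors $t$ satisfy $t\cdot a=t\cdot a'$. Hence
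$$\sum_{t,z}\left(N(t,z)-|A|/q\right)^2=|A|q^5+|A|(|A|-1)q^4-|A|^2q^4\leq |A|q^5.$$
Each $t$ that is not typical contributes at least $|A|^2/(4q^2)$ to the sum.
\end{proof}

\subsection{The graph}

Let $\theta=1/(400|\Delta|)$, and let $p_0$ be a prime which is a sufficiently large absolute constant. Choose primes $p_{j+1}$ between $2^{p_j}$ and $2^{p_j+1}$. Let $\FF_j$ be the field of order $q_j=p_j^2$, let $\gamma_j$ generate its multiplicative group, and put $T_j=\FF_j^5$. We regard $\FF_j$ as the first coordinate axis of $T_j$. Note that $|T_k|\geq\tow(k)$. For $j\geq 1$ we have $|T_j|\leq 2^{q_{j-1}}$, so we can assign to the elements $\tau\in T_j$ distinct functions $f_\tau:\FF_{j-1}\to\Delta$ from the code of Lemma \ref{code}.

Let $\mathcal{G}_j$ consist of the following affine maps of $\FF_j$: the maps $g_1,\ldots,g_D$ of Lemma \ref{code}, the identity, multiplication by $\gamma_j^{-1}$, and the constants $1$ and $\gamma_j^{-1}$. We shall need to verify equations $t_1\cdot t_2=g(t_3\cdot t_4)$, where $t_i\in T_j$ and $g\in\mathcal{G}_j$. Write each $t_i$ as a sum $r_{i1}+r_{i2}$ of two {\it shares}. Expanding the products, and absorbing the constant term of $g$ into one of the summands, gives an identity
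\begin{equation}\label{expand}
t_1\cdot t_2-g(t_3\cdot t_4)=\phi_{g,1}+\cdots+\phi_{g,8},
\end{equation}
in which each $\phi_{g,m}$ is a function of just two shares $r_{i\alpha},r_{i'\beta}$ with $i\neq i'$.

For each level $j=0,\ldots,k$ there are $17$ {\it slots} $(j,s)$, where $s$ is one of the symbols $0$, $r_{i\alpha}$ ($i\in[4]$, $\alpha\in[2]$), or $w_m$ ($m\in\mathbb{Z}_8$). Each part of $\Gamma$ has a level and a list of slots. A vertex $x$ of the part has a {\it value} $x[j,s]\in T_j$ in each slot $(j,s)$ of the list, and we say that $x$ {\it holds} these slots. We call $x[j,0]$ the {\it $j$-label} of $x$. The vertices of a part of level $j$ hold $(i,0)$ for every $i<j$, and in addition the following slots of level $j$.
\begin{itemize}
\item For each $s$, the part $E_{j,s}$ holds $(j,s)$.
\item For $j\geq 1$ and each $s$, the part $O_{j,s}$ holds $(j,s)$.
\item For $j\geq 1$, each $s$ and each $\sigma\in\Delta$, the part $Y_{j,s,\sigma}$ holds no slot of level $j$.
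\item For $i\in[4]$, the part $S_{j,i}$ holds $(j,0),(j,r_{i1}),(j,r_{i2})$. The first value must be the sum of the other two. These vertices are {\it splitters}.
\item For $g\in\mathcal{G}_j$ and $m\in\mathbb{Z}_8$, the part $M_{j,g,m}$ holds the slots of the two shares in $\phi_{g,m}$, and also $(j,w_{m-1})$ and $(j,w_m)$. The values must satisfy $w_m=w_{m-1}+\phi_{g,m}$. These vertices are {\it adders}.
\end{itemize}
The parts are disjoint, and each has exactly one vertex for every admissible choice of values. Thus each value of a random vertex of a part is uniformly distributed, and its labels below the level of the part are independent of each other and of the remaining values.

We now define the edges belonging to a slot $(j,s)$. When the slot is understood, we drop it from the names of the parts. If $j\geq 1$, we also write $\FF,q,\gamma$ for $\FF_{j-1},q_{j-1},\gamma_{j-1}$, and put
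$$f_x=f_{x[j,s]},\qquad \ip{x}{y}=x[j-1,0]\cdot y[j-1,0].$$
Let $K(0)=K(1)=\emptyset$ and $K(\gamma^m)=\{\gamma,\gamma^2,\ldots,\gamma^m\}$ for $1\leq m\leq q-2$. For every vertex $x$ holding $(j,s)$:
\begin{itemize}
\item if $x\notin O$, then $x$ is adjacent to $e\in E$ exactly when $x[j,s]=e[j,s]$;
\item $x$ is adjacent to $o\in O$ exactly when $f_x$ and $f_o$ agree on $K(\ip{x}{o})$;
\item $x$ is adjacent to $y\in Y_\sigma$ exactly when $f_x(\ip{x}{y})=\sigma$.
\end{itemize}
For $j=0$ only the first item applies. There are no other edges. The first item is symmetric on $E$ and the second on $O$, and all vertices of these parts have loops. Definitions for different slots do not conflict, because the parts $E_{j,s},O_{j,s},Y_{j,s,\sigma}$ hold no slot of level at least $j$ other than $(j,s)$.

Let $P=S_{k,1}$ and $P'=E_{k,0}$. The density between them is $1/|T_k|\leq 1/\tow(k)$.

\subsection{The rules}

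Suppose that two variables range over vertices that hold $(j,s)$ and are not in $O_{j,s}$. A {\it link} between them in this slot is a path of two or three premises whose inner vertices are new variables with range $E_{j,s}$. If the premises of a link are edges of $\Gamma$, then its ends have the same value in the slot.

Let $x_1,\ldots,x_4$ be variables, not necessarily distinct, ranging over parts of level at least $j\geq 1$, and let $g\in\mathcal{G}_{j-1}$. A {\it check} of the equation $\ip{x_1}{x_2}=g(\ip{x_3}{x_4})$ consists of twelve new variables, one for each $S_{j-1,i}$ and one for each $M_{j-1,g,m}$, with the following links of level $j-1$. Link $x_i$ to the $i$th splitter in slot $0$. For each of the two shares of each adder, link the adder to the splitter holding that share, in the slot of the share. Link adder $m$ to adder $m+1$ in slot $w_m$.

If all premises of a check are edges of $\Gamma$, then summing the eight relations $w_m=w_{m-1}+\phi_{g,m}$ and using (\ref{expand}) shows that the equation holds. To check that $\ip{x_1}{x_2}$ equals $1$ or $\gamma^{-1}$, we use a constant map $g$ with $x_3=x_1$ and $x_4=x_2$.

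For each slot $(j,s)$ with $j\geq 1$ we impose the rules below. The variable $x$ ranges over all vertices holding $(j,s)$, except that $O$ is excluded in (R4). The variables $o,o',o''$ range over $O$, and $e$ ranges over $E$.
\begin{enumerate}
\item[(R1)] For each inference $(I,(\sigma_i)_{i\in I},\sigma)$, take variables $y\in Y_\sigma$ and $y_i\in Y_{\sigma_i}$. The premises are the pairs $xy_i$ and checks of $\ip{x}{y_i}=g_i(\ip{x}{y})$ for $i\in I$. The conclusion is $xy$.
\item[(R2)] The premises are a check of $\ip{x}{o}=1$. The conclusion is $xo$.
\item[(R3)] For each $\sigma\in\Delta$, take variables $y,y'\in Y_\sigma$. The premises are $xo'$, $o'o''$, $o''o$, $xy$, $oy'$, checks that each of $\ip{x}{o'}$, $\ip{o'}{o''}$, $\ip{o''}{o}$ equals $\gamma^{-1}\ip{x}{o}$, and checks that each of $\ip{x}{y}$, $\ip{o}{y'}$ equals $\ip{x}{o}$. The conclusion is $xo$.
\item[(R4)] The premises are $xo'$, $o'o''$, $o''e$, and checks that each of $\ip{x}{o'}$, $\ip{o'}{o''}$, $\ip{o''}{e}$ equals $\gamma^{-1}$. The conclusion is $xe$.
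\end{enumerate}
There are $O(k)$ rules, each with a bounded number of variables. Without its checks, each rule is bipartite. We put the splitters and adders on either side, and choose the length of each link so that the whole rule is bipartite.

The graph $\Gamma$ obeys (R1) by the definition of an inference, and (R2) because $K(1)=\emptyset$. It obeys (R3) because $K(z)\subseteq K(\gamma^{-1}z)\cup\{z\}$ for every $z$. The premises of (R4) imply that $f_x$ and $f_e$ agree on $K(\gamma^{-1})=\FF\setminus\{0,1\}$. They are then equal by Lemma \ref{code}, so $\Gamma$ obeys (R4). This proves part (i) of Theorem \ref{force}.

\subsection{The edges cannot be removed}

Let $\kappa=1/(2|T_0|)\leq\theta$ and $\eta=\kappa\theta^2/8$. Let $\Gamma'$ obey the rules and have loss at most $\eta$. Call a vertex {\it damaged} if it is not in $\Gamma'$, or if it has lost its edges to more than a $\kappa$-fraction of the vertices of some part. Then
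\begin{equation}\label{damage}
\sum_{x\ \mathrm{damaged}}\nu(x)\leq 2\eta/\kappa=\theta^2/4.
\end{equation}
A {\it fiber} over $\tau\in T_j$ is the set of vertices of one part $E_{j,s}$ or $O_{j,s}$ with value $\tau$ in slot $(j,s)$, or the set of vertices of one part $S_{j,i}$ with $j$-label $\tau$. Call $\tau$ {\it bad} if more than a $\theta$-fraction of some fiber over $\tau$ is damaged. Distinct fibers are disjoint, and each fiber over $\tau$ is a $1/|T_j|$-fraction of its part. So if $\beta_j$ is the fraction of $T_j$ that is bad, then (\ref{damage}) gives $\sum_j\beta_j\leq\theta/4$.

A vertex is {\it $0$-good} if it is not damaged and none of its values is bad. Suppose that $(j-1)$-good vertices have been defined. Let $A_{j,s}(\tau)$ be the set of $(j-1)$-labels of the $(j-1)$-good vertices in the fiber of $O_{j,s}$ over $\tau$. Let $B_{j,s}(\sigma)$ be the set of $(j-1)$-labels of the $(j-1)$-good vertices of $Y_{j,s,\sigma}$. A $(j-1)$-good vertex $x$ is {\it $j$-good} if, for each slot $(j,s)$ that it holds, the $1+|\Delta|$ sets
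$$A_{j,s}(x[j,s])\qquad\mbox{and}\qquad B_{j,s}(\sigma),\quad\sigma\in\Delta,$$
are nonempty and its $(j-1)$-label is typical for all of them. A vertex is {\it good} if it is $k$-good. Note that a $j$-good vertex holding no slot of level above $j$ is good.

\begin{lemma}\label{manygood}
Let $W$ be a part, or a fiber over a value that is not bad. For each $0\leq i\leq k$, at least a $(1-3\theta)$-fraction of $W$ is $i$-good. Consequently each $B_{j,s}(\sigma)$, and each $A_{j,s}(\tau)$ with $\tau$ not bad, contains at least half of $T_{j-1}$.
\end{lemma}
\begin{proof}
Since labels are uniformly distributed, the second assertion for $j$ follows from the first for $i=j-1$. We prove the first by induction on $i$.

Let $x$ be a uniformly random vertex of $W$. It is damaged with probability at most $\theta$. It has at most four values of each level, and each of them, except the one prescribed by a fiber, is uniformly distributed. So it has a bad value with probability at most $4\sum_j\beta_j\leq\theta$.

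Now let $(j,s)$ be a slot held by $x$, with $1\leq j\leq i$, and condition on a value $x[j,s]$ that is not bad. The $(j-1)$-label of $x$ is still uniform. By induction, each of the $1+|\Delta|$ relevant sets has size at least $q_{j-1}^5/2$. By Lemma \ref{typical}, at most $8q_{j-1}^2$ labels fail to be typical for any one of them. Summing over the slots, the probability that $x$ is $0$-good but not $i$-good is at most $32(1+|\Delta|)\sum_j q_j^{-3}\leq\theta$, as $p_0$ is large.
\end{proof}

\begin{lemma}\label{equal}
Let $x\notin O_{j,s}$ and $e\in E_{j,s}$ be good vertices, possibly equal, with the same value in slot $(j,s)$. Then $xe$ is an edge of $\Gamma'$.
\end{lemma}
\begin{proof}
We use induction on $j$. Since $|E_{0,s}|=|T_0|<1/\kappa$, a good vertex has lost no edge to $E_{0,s}$. This settles $j=0$. Let $j\geq 1$, and assume the lemma for all slots of level $j-1$.

\medskip\noindent
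{\bf Step 1.} {\it If good vertices $x_1,\ldots,x_4$ satisfy $\ip{x_1}{x_2}=g(\ip{x_3}{x_4})$, then the new variables in a check of this equation can be assigned so that all its premises are edges of $\Gamma'$.}

Choose $r_{11},r_{21},r_{31},r_{41},w_0\in T_{j-1}$ independently and uniformly. Put $r_{i2}=x_i[j-1,0]-r_{i1}$ and $w_m=w_{m-1}+\phi_{g,m}$. By (\ref{expand}) we have $w_8=w_0$. Take the four splitters and eight adders with these values and with uniformly random lower labels. The $i$th splitter is uniform in a fiber over $x_i[j-1,0]$, which is not bad. Each adder is uniform in its part, because its two shares and $w_{m-1}$ are independent and uniform. As $36\theta<1$, Lemma \ref{manygood} shows that for some choice all twelve vertices are good.

The two ends of each link are now good and have the same value in the slot of the link. This value is not bad, so the part $E$ of that slot has a good vertex with this value. By the induction hypothesis, this vertex is adjacent in $\Gamma'$ to both ends and to itself. Assign it to all inner variables of the link.

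Thus, when applying a rule to good vertices, we may replace each check by the equation it checks.

\medskip\noindent
{\bf Step 2.} {\it If $u$ is good and holds $(j,s)$, then for every $z\in\FF$ there is a good $y\in Y_{f_u(z)}$ with $\ip{u}{y}=z$ which is adjacent to $u$ in $\Gamma'$.}

Let $U$ be the set of $z$ for which this fails. The $(j-1)$-label of $u$ is typical for a nonempty set, so it is nonzero. Hence, for each $z$, exactly a $1/q$-fraction of the vertices $y\in Y_{f_u(z)}$ satisfy $\ip{u}{y}=z$, and all of them are adjacent to $u$ in $\Gamma$. If $z\in U$, each of them either is not good or has lost its edge to $u$. Therefore
$$|U|/q\leq|\Delta|(3\theta+\kappa)\leq 1/100.$$
Suppose $U$ is nonempty, and take $z\in U$ and $I$ from Lemma \ref{code}. For $i\in I$ we have $g_i(z)\notin U$, so $u$ has in $\Gamma'$ a good neighbor $y_i\in Y_{f_u(g_i(z))}$ with $\ip{u}{y_i}=g_i(z)$. Since the label of $u$ is typical for $B_{j,s}(f_u(z))$, there is a good $y\in Y_{f_u(z)}$ with $\ip{u}{y}=z$. By (R1), $uy$ is an edge of $\Gamma'$. This contradicts $z\in U$.

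\medskip
Let $\tau=x[j,s]$, and let $W$ be the set of good vertices with value $\tau$ in slot $(j,s)$.

\medskip\noindent
{\bf Step 3.} {\it For all $u,v\in W$ and $z\in\FF$, there are $o',o''\in W\cap O$ with $\ip{u}{o'}=\ip{o'}{o''}=\ip{o''}{v}=z$.}

Let $L$ be the set of $(j-1)$-labels of the vertices in $W\cap O$. By Lemmas \ref{typical} and \ref{manygood}, $L$ contains all but at most $8(1+|\Delta|)q^2$ elements of $A_{j,s}(\tau)$. Let $L_u=\{t\in L: u[j-1,0]\cdot t=z\}$, and define $L_v$ in the same way. The labels of $u$ and $v$ are typical for $A_{j,s}(\tau)$, so
$$|L_u|,|L_v|\geq q^4/4-8(1+|\Delta|)q^2\geq q^4/5.$$
At most $20q^3<|L_u|$ vectors are not typical for $L_v$. So some $t'\in L_u$ is typical for $L_v$, and $t'\cdot t''=z$ for some $t''\in L_v$. Take $o',o''\in W\cap O$ with labels $t',t''$.

\medskip\noindent
{\bf Step 4.} {\it If $u\in W$, $o\in W\cap O$ and $\ip{u}{o}=\gamma^m$ with $0\leq m\leq q-2$, then $uo$ is an edge of $\Gamma'$.}

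We use induction on $m$. For $m=0$, apply (R2). For $m\geq 1$, apply Step 3 to $u$, $o$ and $z=\gamma^{m-1}$. By induction, $uo'$, $o'o''$ and $o''o$ are edges of $\Gamma'$. Step 2, applied to $u$ and to $o$ with $z=\gamma^m$, supplies the vertices $y,y'$ needed in (R3) with $\sigma=f_\tau(\gamma^m)$. Hence $uo$ is an edge of $\Gamma'$.

\medskip
Finally, apply Step 3 to $x$, $e$ and $z=\gamma^{q-2}=\gamma^{-1}$. By Step 4, $xo'$, $o'o''$ and $o''e$ are edges of $\Gamma'$. By (R4), so is $xe$.
\end{proof}

By Lemma \ref{manygood}, there is a good vertex in $P=S_{k,1}$, and there is a good vertex in $P'=E_{k,0}$ with the same $k$-label. They are adjacent in $\Gamma'$ by Lemma \ref{equal}. This proves part (ii), and with it Theorem \ref{force}. \hfill$\Box$

\section{Testing induced $H$-freeness can require a tower}\label{towersect}

We now express all the rules of Theorem \ref{force} by a single forbidden induced subgraph. Let $\ell$ and $\eta$ be the constants of that theorem.

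Consider graphs whose vertices are marked {\it left} or {\it right}. Let $\mathcal{J}$ contain one copy of each such graph on at most $\ell$ vertices in which every edge joins the two sides. Add to $\mathcal{J}$ two {\it exceptional} graphs: a single edge with both ends left, and a single edge with both ends right. Number the vertices of the disjoint union of the graphs in $\mathcal{J}$ by $1,\ldots,N$. The graph $H$ consists of this union and a clique $Q=\{u_1,\ldots,u_N,v_1,\ldots,v_N\}$. Vertex $i$ is joined to $u_1,\ldots,u_i$ if it is left, and to $v_1,\ldots,v_i$ if it is right. Note that $H$ does not depend on $k$.

Given $k$, take $\Gamma$, $P$, $P'$ and the rules from Theorem \ref{force}. Call the indices $1,\ldots,\ell$ left and the indices $\ell+1,\ldots,2\ell$ right. Let $\Gamma^*$ be the bipartite graph on $V(\Gamma)\times[2\ell]$ in which $(x,a)$ and $(y,b)$ are adjacent if $xy$ is an edge of $\Gamma$ and $a,b$ are on opposite sides.

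A {\it pattern} is a graph $J\in\mathcal{J}$ together with disjoint sets $W_i\subseteq V(\Gamma^*)$, $i\in V(J)$, where $W_i$ lies on the same side as $i$. It {\it occurs} in a graph if one can choose a vertex from each $W_i$ so that the chosen vertices induce $J$, with the vertex from $W_i$ in the role of $i$. We use the following $O(k)$ patterns.
\begin{enumerate}
\item For distinct indices $a,b$ on the same side, take the exceptional edge of that side, with the sets $V(\Gamma)\times\{a\}$ and $V(\Gamma)\times\{b\}$.
\item Take a rule and give its variables distinct indices, so that each premise and the conclusion join opposite sides. Take a graph $J$ on the variables which has only edges between opposite sides, contains the premises, and does not contain the conclusion. A variable with range $W$ and index $a$ receives the set $W\times\{a\}$. We include all patterns that arise in this way.
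\item Take a single edge between opposite sides, with the sets $P\times\{1\}$ and $P'\times\{2\ell\}$.
\end{enumerate}
Patterns of the first two kinds do not occur in $\Gamma^*$, as $\Gamma$ obeys the rules. Let $Z$ be the set of edges of $\Gamma^*$ between $P\times\{1\}$ and $P'\times\{2\ell\}$.

The graph $F$ is obtained from $\Gamma^*$ as follows. For each pattern $\pi=(J,(W_i))$, add a new copy of $H-V(J)$. We call its vertices the {\it anchors} of $\pi$, and denote its copy of $Q$ by $Q_\pi$. For each $i\in V(J)$, join all of $W_i$ to the copies in $Q_\pi$ of the neighbors of $i$ in $Q$. Divide $V(F)$ into $R=O(k)$ classes: the sets $W\times\{a\}$ with $W$ a part of $\Gamma$, and a singleton for each anchor. Give each class weight $1/R$, spread uniformly. The weight of $Z$ is at most $1/\tow(k)$.

\begin{theorem}\label{compile}
The graphs $F$ and $H$ are comparability graphs. Every blow-up of $F$ that avoids $Z$ is induced $H$-free. Every induced $H$-free graph on $V(F)$ differs from $F$ in a set of pairs of weight at least $\eta/R^2$.
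\end{theorem}
\begin{proof}
Order each copy of $Q$ by $v_1<\cdots<v_N<u_N<\cdots<u_1$. Put left vertices below their neighbors in these cliques, and right vertices above theirs. On an edge between a left and a right vertex, put the left end below. On an exceptional edge, put the end with the larger number below if both ends are left, and above if both are right. Suppose $x<y<z$. If $y$ is in a copy of $Q$, then $x<z$, because in this copy the neighbors of a left vertex form a final segment of the $u_i$ and the neighbors of a right vertex form an initial segment of the $v_i$. Otherwise one of $xy,yz$ is an exceptional edge, and $x<z$ because the neighborhoods of its ends in the clique are nested. So this orientation is transitive, both in $F$ and in $H$.

Consider an induced copy of $H$ in a blow-up of $F$, and project it to $F$. Deleting all the cliques $Q_\pi$ from $F$ leaves a triangle-free graph. There are no edges between different cliques $Q_\pi$, and a vertex outside $Q_\pi$ has at most $N$ neighbors in it. So a clique that is not contained in any $Q_\pi$ has at most $N+2<2N$ vertices. It follows that $Q$ projects bijectively onto $Q_\pi$ for some $\pi=(J,(W_i))$. For $i\in V(J)$, the projection of $i$ has exactly $i$ neighbors in $Q_\pi$, and the only such vertices are those of $W_i$. Thus $\pi$ occurs in $\Gamma^*$ on the projected vertices. It must be the third pattern, and so the blow-up does not avoid $Z$.

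Finally, suppose that $F'$ is induced $H$-free and differs from $F$ in weight less than $\eta/R^2$. As $\eta<1$, no pair of anchors has been changed. Let $V'$ be the set of $x\in V(\Gamma)$ such that no pair consisting of an anchor and a vertex $(x,a)$ has been changed. No pattern occurs in the subgraph of $F'$ induced by $V'\times[2\ell]$, since an occurrence together with the anchors of the pattern would induce $H$.

Define $\Gamma'$ on $V'$ by joining $x$ and $y$, possibly equal, if $(x,a)(y,b)$ is an edge of $F'$ for all $a,b$ on opposite sides. Each $x\notin V'$ accounts for a changed pair of weight $\nu(x)/R^2$, and each lost edge $xy$ for a changed pair of weight $\nu(x)\nu(y)/R^2$. These pairs are distinct, so the loss of $\Gamma'$ is at most $\eta$.

We claim that $\Gamma'$ obeys the rules. Suppose that under some assignment the premises of a rule are edges of $\Gamma'$ and the conclusion $xy$ is not. Then $(x,a)(y,b)$ is not an edge of $F'$ for some $a,b$ on opposite sides. Give the two variables of the conclusion the indices $a$ and $b$. Since the rule is bipartite and has at most $\ell$ variables, this extends to a choice of distinct indices as in the second kind of pattern. Pairing the vertex assigned to each variable with its index gives distinct vertices of $V'\times[2\ell]$. No two of them on the same side are adjacent in $F'$, as no pattern of the first kind occurs. The premises are edges of $F'$ and the conclusion is not, so a pattern of the second kind occurs. This contradiction proves the claim.

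By Theorem \ref{force}, $\Gamma'$ has an edge between $P$ and $P'$. Then the third pattern occurs, which is again a contradiction.
\end{proof}

Since $R=O(k)$, for small $\epsilon$ we can choose $k=\Omega(1/\sqrt{\epsilon})$ with $\eta/R^2\geq 4\epsilon$. Blow-ups of comparability graphs are comparability graphs, and hence are perfect. By Theorem \ref{compile}, Lemma \ref{reduce} therefore applies with $\delta=1/\tow(k)$, both to induced $H$-freeness and to the class of induced $H$-free perfect graphs. The resulting bound $\Omega(\tow(k)^{1/4})$ on the number of queries exceeds $\tow(k-1)$ for large $k$. This proves Theorem \ref{towermain}. \hfill$\Box$

\section{Concluding Remarks}

The query complexity of perfectness remains undetermined. We have shown that it is at least exponential, and the known upper bounds rest on the regularity method. The construction of Section \ref{towersect} does not close this gap: its rules are enforced by the perfect graph $H$, and we do not know how to enforce them by odd holes and antiholes alone. Can perfectness be tested with $2^{\epsilon^{-O(1)}}$ queries? By the reduction in \cite{AF}, a positive answer would give an exponential bound in the triangle removal lemma.

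Alon and Fox also asked whether every graph that is $\epsilon$-far from being perfect contains an odd hole or antihole of length polynomial in $\epsilon^{-1}$. The graphs of Section \ref{perfsect} contain induced five-cycles, so they do not bear on this question.

The graph $H$ in Theorem \ref{towermain} is very large. It would be interesting to know for which graphs the induced removal lemma requires a tower, and in particular whether $C_5$ is one of them. Our arguments give nothing for triangles, since they depend on the fact that destroying one induced copy can create another.

\end{document}
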